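# Exact Chalker scaling for Dirac fermions in a random vector potential: Pre-freezing, typical samples, and the dynamical exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine rigorously how low-energy eigenstates are correlated for a 2D Dirac fermion in a Gaussian random vector potential, at every disorder strength $\Delta_A$. We obtain the exponents of all positive joint moments of the local density of states at two energies, one of which may be zero. This includes a proof of the predicted dynamical exponent and its freezing at $\Delta_A=2\pi$. The averaged overlap of eigenstates obeys Chalker scaling, even in the frozen regime. For $\pi/2<\Delta_A<2\pi$, however, its exponent is strictly larger than the one proposed by Chou and Foster, and its first non-analyticity lies at $2\pi/3$. In the same range the overlap in a typical sample is not a power law in energy. We compute its exponent exactly and show that one-parameter scaling fails.

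## I. Introduction

Critical wavefunctions are sparse, yet those at nearby energies occupy the same places. The overlap of their probability densities falls off as a power $E^{-\mu}$ of the energy difference. This property, called Chalker scaling, rests largely on scaling arguments, perturbative expansions and numerics [1,2].

A natural test case is a single Dirac fermion in a random vector potential [3], the simplest surface theory of a class AIII topological superconductor [4]. Its zero modes are known explicitly. They are multifractal, and they freeze when the disorder variance $\Delta_A$ exceeds $2\pi$ [5]. Chou and Foster [6] found numerically that correlations with the excited states survive freezing. From a one-parameter scaling ansatz they obtained

$$\mu_{\rm CF}=(2-d_2)/z,\tag{1.1}$$

where $d_2$ is the *typical* correlation dimension of the zero mode and $z$ is the dynamical exponent. Later work addressed interactions [7] and quantum Hall criticality at finite energy [8]; see Ref. [9] for a recent review.

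The excited states are much less well controlled than the zero modes. The exponent $z$ was predicted by field theory [3,10,11] and by variational bounds on the lowest levels of a finite lattice [12]. Moments of the local density of states were treated by renormalization group methods [11]. For the zero mode, Fyodorov [13] predicted that *averaged* participation ratios undergo a "pre-freezing" transition, and Wong [14] proved this. There are also rigorous exponents for a classical random walk in a logarithmically correlated potential [15]. We know of no earlier proof of the density of states exponent or of Chalker scaling for the Dirac operator.

In this paper we prove three results, valid for all $\Delta_A>0$.

1. The joint moments of the local density of states at two energies obey an exact fusion rule. Its simplest case gives $z$.
2. The averaged overlap obeys Chalker scaling. The exponent agrees with Eq. (1.1) for $\Delta_A\le\pi/2$ and $\Delta_A\ge2\pi$, and differs from it everywhere in between.
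3. The overlap in a typical sample has an explicit exponent. In the intermediate range it depends on $\ln E/\ln L$, where $L$ is the system size, and it also differs from Eq. (1.1).

The main tool is a pair of inequalities that bound the local density of states in a fixed sample through integrals of the zero modes. The probabilistic input is Kahane's moment theorem [16] and standard Gaussian inequalities. Our use of exponential changes of measure follows common practice in that subject, as in Ref. [14].

Section II defines the model, and Sec. III proves the fixed-sample inequalities. Section IV treats the dynamical exponent and the multifractal spectra, and Sec. V treats Chalker scaling. Limitations and open questions are discussed in Sec. VI. The Gaussian estimates are derived in the Appendix.

## II. Model and Symmetry Properties

### A. Hamiltonian and observables

We take $\hat h=\boldsymbol\sigma\cdot(-i\nabla+\mathbf A)$ on a torus of side $L$. The vector potential is centered and Gaussian, with

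$$\mathbb E\,A_i(x)A_j(y)=\Delta_A\,\delta_{ij}\,L^{-2}\sum_{k\ne0}e^{-k^2/2+ik\cdot(x-y)} .$$

This is white noise with the Gaussian cutoff of Ref. [6], in units of the correlation length. Put $\gamma=\sqrt{2\Delta_A/\pi}$ and write $\mathbf A=\nabla\vartheta+\frac\gamma2(-\partial_2X,\partial_1X)$, where $X$ has zero spatial mean. We gauge away $\vartheta$ and regard positions as complex numbers. Then

$$\hat h=\begin{pmatrix}0&D^\dagger\\ D&0\end{pmatrix},\qquad D=-2i\,e^{\gamma X/2}\,\bar\partial\,e^{-\gamma X/2}.$$

There is one zero mode in each spinor component, with densities $p_\pm=e^{\pm\gamma X}/\int e^{\pm\gamma X}$. Let $\Psi_0$ be any fixed combination, so that $|\Psi_0|^2=\alpha p_++(1-\alpha)p_-$ with non-random $\alpha\in[0,1]$.

Let $\Psi_j$ be orthonormal eigenstates with energies $E_j$. Fix $\delta>0$, as small as desired, and define

$$n_E(x)=\sum_{|E_j|\le E}|\Psi_j(x)|^2,\qquad \rho_E(x)=\sum_{E^{1+\delta}<|E_j|\le E}|\Psi_j(x)|^2 .$$

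The zero modes do not contribute to $\rho_E$.

We have $n_E=n_E^++n_E^-$. Here $n_E^+$ is the diagonal of the spectral projector $P_E$ onto $D^\dagger D\le E^2$, and $n_E^-$ is its analogue for $DD^\dagger$. In particular,

$$n_E^+(x)=\sup\{|\psi(x)|^2:\ P_E\psi=\psi,\ \|\psi\|=1\},\tag{2.1}$$

where $\|\cdot\|$ is the $L^2$ norm on the torus. The map $X\to-X$ preserves the ensemble and exchanges the labels $\pm$.

The results involve the constants

$$Q=\begin{cases}2/\gamma+\gamma/2,&\gamma\le2,\\ 2,&\gamma\ge2,\end{cases}\qquad F=\gamma Q,\qquad z=F-1,$$

the length $\ell_E=E^{-1/z}$, and the exponents

$$\zeta_q=\chi\big(\min\{q\gamma,Q\}\big),\qquad \chi(b)=Qb-b^2/2 .\tag{2.2}$$

For every $\gamma>0$ one has $Q\ge2$, $F>2$, $\zeta_0=0$ and $\zeta_1=2$.

### B. The random surface

Let $\Lambda=\lfloor\ln L\rfloor-1$. Let $X_u(x)$ be the mean of $X$ over the disc of radius $e^u$ about $x$. The covariance of $X$ is $2\pi$ times the smoothed Green function of the torus. Hence, for $0\le u,v\le\Lambda+O(1)$,

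$$\mathbb E\,X_u(x)X_v(y)=\Lambda-\max\{u,v,\ln_+d(x,y)\}+O(1),\tag{2.3}$$

where $d$ is the torus distance. This stays true if $X_0$ is replaced by $X$, or a disc by a square of comparable size. In particular, $B_u=X(0)-X_u(0)$ satisfies

$$\mathbb E\,B_uB_v=\min\{u,v\}+O(1).\tag{2.4}$$

Each derivative of $X$ has variance bounded in $L$. Therefore

$$R=\sup_{|y|\le4}\big(|\nabla X|+|\nabla\nabla X|\big)$$

has Gaussian tails, uniformly in $L$.

On $|y|\le4$, both $D^\dagger D$ and $DD^\dagger$ equal $-\nabla^2$ plus lower-order terms with coefficients $O((1+R)^2)$. Interior elliptic regularity gives

$$\sup_{|y|\le3}|\psi(y)|\le Ce^{CR}\|\psi\|\tag{2.5}$$

for $\psi$ in the spectral subspace $[0,1]$ of either operator. Constants $C,c$ never depend on $L$, $E$ or the sample.

## III. Local Density of States in a Fixed Sample

### A. Shell variables

Divide the square $[-L/2,L/2]^2$ into shells. Let $\mathcal A_0$ be the unit disc, let $\mathcal A_u=\{e^{u-1}<|y|\le e^u\}$ for integers $1\le u\le\Lambda$, and let $\mathcal A_{\Lambda+1}$ be the remainder. Sums over $u$ run over these shells.

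Fix an integer $m\ge2z+1$. Fix squares $S_1,\dots,S_m$ whose closed concentric doubles are disjoint and lie in $\{e^{-1}<|y|<1\}$. Define

$$w=e^{\gamma[X-X(0)]},\qquad Y_u=e^{\gamma B_u-Fu},\qquad Z_u^\pm(S)=e^{-Fu}\int_Se^{\pm\gamma[X-X_u(0)]}.$$

Then

$$\int_Sw=Z_u^+(S)/Y_u,\qquad \int_Sw^{-1}=e^{2Fu}\,Y_u\,Z_u^-(S).\tag{3.1}$$

Let $\Theta_u$ be the operator norm on $L^2(\mathcal A_u)$ of the kernel $\sqrt{w(y)/w(y')}\,/|y-y'|$. Replacing $w$ by $1/w$ gives the adjoint kernel, which has the same norm. Set

$$V_u=1+Z_u^+(\mathcal A_u)+Z_u^-(\mathcal A_u)+e^{-zu}\Theta_u,\qquad U_u=1+\max_{j,\pm}\frac1{Z_u^\pm(e^uS_j)},$$

with the convention $U_{\Lambda+1}=1$. The variables $R,U_u,V_u$ are invariant under $X\to-X$.

For a Gaussian variable $\Xi$, let $\mathbb P_\Xi$ be the ensemble reweighted by $e^\Xi/\mathbb Ee^\Xi$. This reweighting shifts the mean of $X(y)$ by $\mathbb E[X(y)\Xi]$ and leaves covariances unchanged.

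**Lemma 1.** *Let $\lambda=Q^2/2z$. For all $k,\epsilon>0$, uniformly in $u$ and $L$,*

$$\mathbb E\,U_u^k+\mathbb E\,V_u^\lambda\le C_{k,\epsilon}\,e^{\epsilon u}.$$

*The same bound holds under $\mathbb P_\Xi$, uniformly over $\Xi=c_1B_{v_1}+c_2B_{v_2}$ with $|c_i|\le Q$.*

The proof is in the Appendix.

### B. Two inequalities

Call $\psi\in H^1$ admissible if it is continuous and $D\psi$ is bounded. Write $\|\eta\|_*=\|\eta\|+\sup_{|y|\le3}|\eta(y)|$.

**Lemma 2.** *(a) For integers $3\le t\le\Lambda$, admissible $\psi$ and $|x|\le1$,*

$$|\psi(x)|\le Ce^{CR}\sqrt{U_t}\Big[\sqrt{Y_t}\,\|\psi\|+\|D\psi\|_*\sum_uV_u\sqrt{Y_u}\,e^{zu-m(u-t)_+}\Big].\tag{3.2}$$

*(b) For $3\le t\le\Lambda-C$ there is an admissible $\psi_t$ with $|\psi_t(0)|\ge\frac12$, with $D\psi_t=0$ on $|y|\le3$, and with*

$$\|D\psi_t\|\le Ce^{-zt}\sqrt{U_t/Y_t},\qquad \|\psi_t\|\le C\sqrt{U_t}\sum_u\frac{V_u}{\sqrt{Y_u}}\,e^{-m(u-t)_+}.\tag{3.3}$$

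*Proof.* We build a cutoff function whose $\bar\partial$ derivative can be placed where it costs least. Let $\nu_j$ be a bounded probability density on $e^tS_j$, and put

$$f_j(y)=\int\frac{x-y'}{y-y'}\,\nu_j(y')\,d^2y',\qquad f=\prod_{j=1}^mf_j,\qquad K(y)=\frac{f(y)}{\pi(y-x)}.$$

Each $f_j$ is continuous, with $f_j(x)=1$ and $\bar\partial f_j=\pi(x-y)\nu_j$. Outside the double of $e^tS_j$ we have $|f_j|\le C\min\{1,e^t/|y|\}$. Since the doubles are disjoint,

$$\bar\partial f=\pi(x-y)\,\omega,\qquad\bar\partial K=\delta_x-\omega,\tag{3.4}$$

where $\omega=\sum_j\nu_j\prod_{i\ne j}f_i$ obeys $|\omega|\le C\sum_j\nu_j$.

Let $\tilde f$ and $\tilde K$ be the sums of $f$ and $K$ over all translates by $L\mathbb Z^2$. They converge because $m\ge3$, and they satisfy Eq. (3.4) on the torus. On the fundamental square they differ from $f$ and $K$ by $O((e^t/L)^m)$ and $O(L^{-1}(e^t/L)^m)$, respectively. Thus, for $y\in\mathcal A_u$,

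$$|\tilde f(y)|+|y-x|\,|\tilde K(y)|\le C\big[e^{-m(u-t)_+}+e^tJ(y)\big],\tag{3.5}$$

where $J(y)=\mathbf 1_{\mathcal A_t}(y)\sum_j\int\nu_j(y')\,|y-y'|^{-1}d^2y'$. By the definition of $\Theta_t$,

$$\|w^{\pm1/2}J\|\le V_t\,e^{zt}\sum_j\|w^{\pm1/2}\nu_j\|.\tag{3.6}$$

(a) Choose $\nu_j\propto w$ on $e^tS_j$. Equation (3.1) gives $\|w^{-1/2}\nu_j\|\le\sqrt{U_tY_t}$. Pairing the second identity in Eq. (3.4) with $\psi/\sqrt w$ yields

$$\frac{|\psi(x)|}{\sqrt{w(x)}}\le\int\frac{|\omega|\,|\psi|}{\sqrt w}+\frac12\int\frac{|\tilde K|\,|D\psi|}{\sqrt w}.$$

The first integral is at most $C\sqrt{U_tY_t}\,\|\psi\|$. We split the second using Eq. (3.5).

- On a shell $u\ge2$, the first term of Eq. (3.5) contributes at most $Ce^{-u-m(u-t)_+}e^{Fu}\sqrt{V_uY_u}\,\|D\psi\|$, by Cauchy–Schwarz and Eq. (3.1).
- The term containing $J$ contributes at most $CV_te^{zt}\sqrt{U_tY_t}\,\|D\psi\|$, by Eq. (3.6).
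- The shells $u=0,1$ contribute at most $Ce^{CR}\sup_{|y|\le3}|D\psi|$.

Now use $F-1=z$, $w(x)\le e^{CR}$ and $Y_0\ge e^{-CR}$ to obtain Eq. (3.2).

(b) Choose $x=0$ and $\nu_j\propto w^{-1}$, and put $\psi_t=\sqrt w\,\tilde f$. Then $\psi_t(0)=1+O((e^t/L)^m)$, and $D\psi_t$ is supported in $\mathcal A_t$. Equation (3.1) gives $\|w^{1/2}\nu_j\|\le e^{-Ft}\sqrt{U_t/Y_t}$. The first bound in Eq. (3.3) follows from Eq. (3.4). The second follows from Eqs. (3.1), (3.5) and (3.6). ∎

### C. A two-sided estimate

Let $T=\lfloor\ln\ell_E\rfloor$, so that $e^{-z(T+1)}<E\le e^{-zT}$. For small $\epsilon>0$, the symbol $\lesssim$ denotes an inequality up to a factor $e^{C\epsilon T}$, valid for large $T$, with $C$ independent of $\epsilon$.

Let $g$ be a function with $g(0)=0$ and slope between $-F$ and $0$. Call the origin *regular* if

$$\max\{R,\ \ln U_u,\ \ln V_u,\ |\ln Y_u-g(u)|\}\le\epsilon(T+u)\quad\text{for all }u.\tag{3.7}$$

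Regularity at other points is defined by translation. Regularity for one value of $T$ implies it for all larger values.

**Lemma 3.** *Suppose $T/\Lambda$ is bounded by a constant less than one, and $\epsilon$ is small. At a regular origin,*

$$e^{g(T)}\lesssim n_E^+(0)\lesssim e^{g(T)}.$$

*Proof.* The function $zu+g(u)/2$ has slope between $c_0=F/2-1>0$ and $z$. The function $-g(u)/2$ has slope between $0$ and $z$. So the sums in Lemma 2 are dominated by $u=t$, in the sense of $\lesssim$. For $t\le2T$ in the range of that lemma we get

$$|\psi(0)|\lesssim e^{g(t)/2}\big(\|\psi\|+e^{zt}\|D\psi\|_*\big),\tag{3.8}$$

$$\|\psi_t\|\lesssim e^{-g(t)/2},\qquad\|D\psi_t\|\lesssim e^{-zt-g(t)/2}.\tag{3.9}$$

If $P_E\psi=\psi$, then $D\psi$ lies in the subspace $DD^\dagger\le E^2$. Equation (2.5) then gives $\|D\psi\|_*\lesssim\|D\psi\|\le E\|\psi\|$. The upper bound follows from Eq. (2.1) and Eq. (3.8) with $t=T$.

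For the lower bound, take $t'=T+k$ and $\eta=(1-P_E)\psi_{t'}$. The spectral theorem gives $\|\eta\|\le\|D\psi_{t'}\|/E$ and $\|D\eta\|\le\|D\psi_{t'}\|$. On $|y|\le3$ we have $D\eta=-DP_E\psi_{t'}$, so Eq. (2.5) gives $\|D\eta\|_*\lesssim\|D\psi_{t'}\|$.

Apply Eq. (3.8) to $\eta$ with $t=T$, and then Eq. (3.9) at $t'$:

$$|\eta(0)|\lesssim e^{zT+g(T)/2}\,\|D\psi_{t'}\|\lesssim e^{-c_0k}.$$

Choose $k=\lceil C'\epsilon T\rceil$ with $C'$ large enough that $|\eta(0)|\le\frac14$. For small $\epsilon$ this respects $t'\le\min\{2T,\Lambda-C\}$. Then $|P_E\psi_{t'}(0)|\ge\frac14$, and Eq. (2.1) gives

$$n_E^+(0)\ge\frac1{16\|\psi_{t'}\|^2}\gtrsim e^{g(t')}\gtrsim e^{g(T)}.\qquad∎$$

## IV. Dynamical Exponent and Multifractal Spectra

**Theorem 1.** *Fix $\Delta_A>0$, $0<s<1$, $\theta\ge0$ and $q>0$. Let $\ell\to\infty$, and choose $E$ so that $\ell_E=\ell^s$. Let $\varrho$ denote either*

*(i) $|\Psi_0|^2$, with $L=\ell$; or*

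*(ii) $\rho_{E_0}$, with $\ell_{E_0}=\ell$ and any $L\ge\ell^{1+\delta}$.*

*Then*

$$\mathbb E\big[\varrho(x)^\theta\rho_E(x)^q\big]=\ell^{\,-s\zeta_{\theta+q}-(1-s)\zeta_\theta+o(1)}.\tag{4.1}$$

*In case (ii) the error is uniform in $L$. The same holds with $n$ in place of $\rho$.*

Equation (4.1) has the form expected from the operator product expansion at a multifractal critical point [17]. The theorem establishes it for all positive orders, including those at which $\zeta_q$ has saturated.

Setting $\theta=0$ gives $\mathbb E\,n_E^q=E^{\zeta_q/z+o(1)}$. By uniformity in $L$, this also holds when $L\to\infty$ is taken first. For $q=1$ we obtain the integrated density of states,

$$N(E)=E^{2/z+o(1)},\qquad z=\begin{cases}1+\Delta_A/\pi,&\Delta_A\le2\pi,\\ 4\sqrt{\Delta_A/2\pi}-1,&\Delta_A\ge2\pi.\end{cases}$$

This proves the prediction of Refs. [3,10–12].

In the proof, put $T_0=\Lambda$ in case (i) and $T_0=\lfloor\ln\ell\rfloor$ in case (ii). Thus $T/T_0\to s$.

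### A. Upper bound

A bar will denote the supremum over $|x|\le1$. We prove the upper bound for the barred quantities, as needed in Sec. V.

We may restrict to the event on which $R\le\epsilon T$ and $\ln U_t\le\epsilon T$ for all $t\le T_0$. By Lemma 1, its complement has probability smaller than any exponential in $T$. By Eq. (2.5), $\bar n_E$ and $\bar\varrho$ are at most $Ce^{CR}$, so Cauchy–Schwarz shows that the complement is negligible. On the event itself, $\bar n_E\lesssim1$, $\bar\varrho\lesssim1$ and $Y_0\gtrsim1$.

The variables $V_u$ cannot be removed in this way, because Lemma 1 controls only their low moments. Instead we let the length scale depend on them. Put

$$V=\max_uV_u\,e^{-(u-T_0)_+}\ge1,\qquad t=\lfloor T-z^{-1}\ln V\rfloor .$$

We claim that for $a>0$ and $0\le\kappa\le aF$,

$$(\bar n_E^+)^a\lesssim e^{-\kappa T}\,V^{\kappa/z}\sum_ue^{\kappa u-aF(u-T_0)_+}\,Y_u^a.\tag{4.2}$$

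If $t<3$, the prefactor is at least $e^{-3\kappa}$, and the term $u=0$ suffices.

If $t\ge3$, then $EV_u\le e^{-zt+(u-t)_+}$. Since $m-1\ge2z$, Eqs. (2.1), (2.5) and (3.2) give

$$(\bar n_E^+)^{1/2}\lesssim\sum_ue^{-z|u-t|}\sqrt{Y_u}.$$

Because $z>F/2$, this implies $\bar n_E^+\lesssim\max_ue^{-F|u-t|}Y_u$. The claim now follows from

$$e^{-aF|u-t|}\le e^{\kappa(u-t)-aF(u-T_0)_+},\qquad e^{-\kappa t}\le Ce^{-\kappa T}V^{\kappa/z}.$$

Equation (4.2), with $T_0$ in place of $T$, holds for $\bar n_{E_0}^+$ by the same argument. In case (i) it also holds for $\bar p_+$, since Eq. (3.1) gives $\bar p_+\le e^{CR}U_\Lambda Y_\Lambda$. For the minus components, $B_u$ changes sign in $Y_u$.

Now choose

$$b_1=\min\{(\theta+q)\gamma,Q\},\qquad b_2=\min\{\theta\gamma,Q\},\tag{4.3}$$

and set $a_0=b_2/\gamma\le\theta$ and $a=(b_1-b_2)/\gamma\le q$. Then $\bar\varrho^{\,\theta}\bar n_E^q\lesssim\bar\varrho^{\,a_0}\bar n_E^a$.

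Apply Eq. (4.2) to the two factors, with $\kappa_0=\chi(b_2)\in[0,a_0F]$ and $\kappa=\chi(b_1)-\chi(b_2)\in[0,aF]$. A factor with exponent zero is omitted. By Eq. (2.4) and $\min\{u,v\}\le u$,

$$\mathbb E\big[Y_v^{a_0}Y_u^a\big]\le Ce^{-\kappa_0v-\kappa u},$$

for either sign of $B_u$ and of $B_v$. This cancels the growing factors in the two sums.

Each term is then left with the expectation of $V^{\chi(b_1)/z}$ in the ensemble reweighted by $Y_v^{a_0}Y_u^a$. Since $\chi(b_1)/z\le Q^2/2z=\lambda$, Lemma 1 bounds this by

$$\sum_{u'}e^{-\lambda(u'-T_0)_+}\,\mathbb E_\Xi V_{u'}^\lambda\lesssim1 .$$

The remaining sums over $u$ and $v$ are $O(T^2)$. Hence

$$\mathbb E\big[\bar\varrho^{\,\theta}\,\bar n_E^q\big]\lesssim e^{-\kappa_0T_0-\kappa T}=e^{-\zeta_{\theta+q}T-\zeta_\theta(T_0-T)}.\tag{4.4}$$

### B. Lower bound

Take any $0\le b_2\le b_1<Q$. Let $b(u)$ equal $b_1$ on $[0,T]$, $b_2$ on $(T,T_0]$, and zero beyond. Define

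$$g(u)=-\gamma\int_0^u(Q-b),\qquad\Xi=(b_1-b_2)B_T+b_2B_{T_0},\qquad I=\tfrac12\int b^2 .$$

Under $\mathbb P_\Xi$, the variable $\ln Y_u$ is Gaussian with mean $g(u)+O(1)$ and variance $O(u+1)$. The derivatives of $X$ are shifted by $O(\sqrt T)$, by Cauchy–Schwarz. Gaussian tail bounds, Lemma 1 and Markov's inequality therefore show that condition (3.7) fails on shell $u$ with probability at most $C_\epsilon e^{-c_\epsilon(T+u)}$. Summing over $u$,

$$\mathbb P_\Xi(0\text{ is not regular})\le C_\epsilon e^{-c_\epsilon T}.\tag{4.5}$$

At a regular origin, $e^\Xi/\mathbb Ee^\Xi=e^{I+O(\epsilon T)}$. Hence $\mathbb P(0\text{ is regular})\gtrsim e^{-I}$.

We next show that at a regular origin

$$\rho_E(0)\gtrsim e^{g(T)},\qquad\varrho(0)\gtrsim e^{g(T_0)}.\tag{4.6}$$

Take $E'=E^{1+\delta'}$, with $\delta'\le\delta$ small enough that Lemma 3 applies to $E'$. The slope of $g$ is at most $-\gamma(Q-b_1)<0$. For small $\epsilon$, that lemma therefore gives $n_{E'}^+(0)\le\frac12n_E^+(0)$. Since $\rho_E\ge n_E^+-n_{E'}^+$, the first bound follows. The same argument treats $\varrho$ in case (ii).

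In case (i) we may assume $\alpha\ge\frac12$ by symmetry. Equation (3.1) then gives $1/p_+(0)\le\sum_uV_u/Y_u\lesssim e^{-g(\Lambda)}$, which is the second bound.

It follows that the moment in Eq. (4.1) is $\gtrsim e^{-I+\theta g(T_0)+qg(T)}$. This exponent equals

$$-T\big[\tfrac12b_1^2+(\theta+q)\gamma(Q-b_1)\big]-(T_0-T)\big[\tfrac12b_2^2+\theta\gamma(Q-b_2)\big].$$

Let $\epsilon\to0$, and then let $b_1,b_2$ tend to the values in Eq. (4.3). The brackets tend to $\zeta_{\theta+q}$ and $\zeta_\theta$. Together with Eq. (4.4) and $\rho\le n$, this proves Theorem 1. ∎

## V. Chalker Scaling

Let $\mathcal N=\int\rho_E$ be the number of levels in the energy window, and let $W=\int|\Psi_0|^2\rho_E$. Define

$$\mathcal C=W/\mathcal N,\qquad\mathcal C_{\rm av}=\mathbb EW/\mathbb E\mathcal N .$$

Thus $\mathcal C$ is the overlap $\int|\Psi_0|^2|\Psi_j|^2$ studied in Ref. [6], averaged over the window in one sample. The quantity $\mathcal C_{\rm av}$ pools the levels of all samples. We take

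$$E=L^{-sz},\qquad0<s<1,$$

which spans the scaling range $L^{-z}\ll E\ll1$.

### A. Disorder average

Theorem 1 gives the following.

**Corollary.** *For every $\Delta_A>0$, $\mathcal C_{\rm av}=L^{-2}E^{-\mu+o(1)}$, where $\mu=(4-\zeta_2)/z$. Explicitly,*

$$\mu=\begin{cases}\dfrac{2\Delta_A/\pi}{1+\Delta_A/\pi},&\Delta_A\le\dfrac{2\pi}3,\\[3mm] \dfrac{3-\pi/\Delta_A-\Delta_A/4\pi}{1+\Delta_A/\pi},&\dfrac{2\pi}3\le\Delta_A\le2\pi,\\[3mm] \dfrac2{4\sqrt{\Delta_A/2\pi}-1},&\Delta_A\ge2\pi.\end{cases}\tag{5.1}$$

*For two nonzero energies as in Theorem 1(ii), uniformly in $L$,*

$$\frac{\mathbb E[\rho_{E_0}(x)\rho_E(x)]}{\mathbb E\rho_{E_0}(x)\;\mathbb E\rho_E(x)}=E^{-\mu+o(1)}.$$

So $d_2$ in Eq. (1.1) must be replaced by $\zeta_2-2$, which is the averaged zero-mode dimension of Refs. [13,14]. The two dimensions agree for $\gamma\le1$ and for $\gamma\ge2$.

In the range $1<\gamma<2$, that is $\pi/2<\Delta_A<2\pi$, the typical dimension is $d_2=(2-\gamma)^2$ [5]. Equation (2.2) gives

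$$d_2=\max_{0<\theta\le1}\frac{\zeta_{2\theta}-2}{\theta},\quad\text{attained only at }\theta=1/\gamma.\tag{5.2}$$

Therefore $\zeta_2-2<d_2$, and $\mu>\mu_{\rm CF}$ throughout this range.

### B. Typical samples

One might expect Eq. (1.1) to survive as a statement about typical samples. The next result shows that it does not.

**Theorem 2.** *Fix $\Delta_A>0$ and $0<s<1$. As $L\to\infty$, with $o(1)\to0$ in probability,*

$$\mathcal N=L^{2-2s+o(1)},\qquad\mathcal C=L^{-2+2s-\sigma(s)+o(1)},$$

*where*

$$\sigma(s)=\max_{0<\theta\le1}\frac{s\zeta_{2\theta}+(1-s)\zeta_\theta-2}{\theta}.\tag{5.3}$$

*Proof. Upper bounds.* The bound on $\mathcal N$ follows from Theorem 1 and Markov's inequality. For $W$, cover the torus by $O(L^2)$ unit discs. For $\theta\le1$, subadditivity of the power $\theta$ and Eq. (4.4) give

$$\mathbb EW^\theta\le CL^2\,\mathbb E\big[\bar\varrho^{\,\theta}\bar n_E^\theta\big]\le L^{2-s\zeta_{2\theta}-(1-s)\zeta_\theta+o(1)}.$$

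Markov's inequality yields $W\le L^{-\sigma(s)+o(1)}$.

*Area of the regular set.* Use the construction of Sec. IV B with $T_0=\Lambda$, and assume

$$\Sigma\equiv2-\tfrac12\big[sb_1^2+(1-s)b_2^2\big]>0 .$$

Let $\Xi(x)$ be the translate of $\Xi$ to the point $x$, and put $l=\min\{\ln_+d(x,y),\Lambda\}$. By Eq. (2.3), and because $b$ is non-increasing,

$$\mathbb E\,\Xi(x)\Xi(y)=\int_l^\Lambda b^2+O(1)\le\frac{2I}\Lambda\,(\Lambda-l)+O(1).$$

Here $2I/\Lambda\to4-2\Sigma<4$. So Eq. (A2) of the Appendix applies on a square of side $L/2$. It shows that $M(x)=e^{\Xi(x)}/\mathbb Ee^\Xi$ has integral at least $L^{2-o(1)}$ in probability.

By Eq. (4.5), the irregular points contribute at most $C_\epsilon L^2e^{-c_\epsilon T}$ to the mean of this integral, which is negligible. At regular points $M\lesssim e^I$. With probability tending to one, the regular set therefore has area $\gtrsim L^2e^{-I}=L^{\Sigma+o(1)}$.

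*Lower bounds.* Integrate Eq. (4.6) over the regular set and let $\epsilon\to0$. This gives

$$\mathcal N\ge L^{\Sigma-s\gamma(Q-b_1)-o(1)},\qquad W\ge L^{\Sigma-2s\gamma(Q-b_1)-(1-s)\gamma(Q-b_2)-o(1)}.\tag{5.4}$$

By continuity, these bounds extend to $b_1\le Q$ and $\Sigma\ge0$.

For $\mathcal N$, choose $b_1=\min\{\gamma,2\}$ and $b_2=0$. The exponent is then $2-2s$.

For $W$, put $b_2=\theta\gamma$ and $b_1=\min\{2\theta\gamma,Q\}$. Take the largest $\theta\le1$ for which $\Sigma\ge0$. Since $Q\ge2$, this forces $b_2\le2$, and hence $b_2\le b_1$.

Either $\theta=1$ or $\Sigma=0$, so $\Sigma=\theta\Sigma$. Either $b_1=2\theta\gamma$ or $b_1=Q$, so $b_1(Q-b_1)=2\theta\gamma(Q-b_1)$. Using $\chi(b)=b(Q-b)+b^2/2$, we find

$$s\zeta_{2\theta}+(1-s)\zeta_\theta-2=\theta\big[-\Sigma+2s\gamma(Q-b_1)+(1-s)\gamma(Q-b_2)\big].$$

The lower bound (5.4) thus matches the upper bound at this $\theta$, which is therefore a maximizer in Eq. (5.3). ∎

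The optimization has the structure of a two-level generalized random energy model [18]. The two levels are the length scales below and above $\ell_E$.

For $\gamma\le1$ or $\gamma\ge2$, the maximizer just found gives $\sigma(s)=s(\zeta_2-2)$. Typical and averaged overlaps then have the same exponent.

For $1<\gamma<2$, put

$$s_*=\frac{4-\gamma^2}{\min\{2\gamma,Q\}^2-\gamma^2}\in\big[\tfrac23,1\big).$$

Solving $\Sigma=0$ for $s>s_*$ gives

$$\sigma(s)=\begin{cases}s(\zeta_2-2),&s\le s_*,\\ (1-s)F-\gamma\sqrt{(1-s)(4-sQ^2)},&s>s_*,\ \ Q^2(1+3s)<16,\\ (1+s)F-2\gamma\sqrt{1+3s},&s>s_*,\ \ Q^2(1+3s)\ge16.\end{cases}$$

Three consequences follow in this range.

First, a single sample shows the averaged exponent (5.1) whenever $s\le s_*$. This is always the case when $L\ge\ell_E^{3/2}$.

Second, Eq. (1.1) would require $\sigma(s)=sd_2$, whereas $\sigma(s)<sd_2$ for every $0<s<1$. To see this, write the quotient in Eq. (5.3) as

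$$s\,\frac{\zeta_{2\theta}-2}\theta+(1-s)\,\frac{\zeta_\theta-2}\theta .$$

By Eq. (5.2), the first term is at most $sd_2$, with equality only at $\theta=1/\gamma$. The second is at most zero, with equality only at $\theta=1$.

Third, no scaling form $\mathcal C\sim L^{-d_2}\Phi(EL^z)$ can hold. By Theorem 2, $\ln\Phi(x)/\ln x$ would have a limit, and this would make $\sigma$ affine in $s$. But $\sigma$ equals $s(\zeta_2-2)$ for small $s$ and tends to $d_2>\zeta_2-2$ as $s\to1$.

## VI. Discussion

The overlap is controlled by the participation ratio of the zero mode in boxes of side $\ell_E$. A large sample contains many such boxes, including ones too rare to occur in a typical sample of size $\ell_E$. The overlap sums over boxes, so it performs its own disorder average. This is why the averaged dimension appears in Eq. (5.1). For $s>s_*$ the supply of boxes runs out, and the typical dimension is recovered only as $s\to1$.

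The qualitative conclusion of Ref. [6] is confirmed. Even in the frozen regime, the overlap with excited states exceeds the uncorrelated value $L^{-2}$ by a power of $1/E$.

The quantitative correction is modest and would be hard to resolve in small systems. At $\Delta_A=\pi$, Eq. (5.1) gives $\mu=7/8$, while Eq. (1.1) gives $2\sqrt2-2\approx0.83$. Typical samples at this disorder strength show the value $7/8$ for all $s\le4/5$.

Our results determine exponents, and do not give prefactors or logarithmic corrections. They concern sums over windows $E^{1+\delta}<|E_j|\le E$ rather than individual excited states. They therefore do not decide level statistics or delocalization at fixed energy.

Two extensions remain open. For the lattice model of Ref. [12], one needs a discrete version of the product construction in Lemma 2. For non-abelian disorder, the weight $w$ becomes a matrix and Lemma 1 needs a replacement.

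## Appendix: Gaussian Estimates

### 1. Input from multiplicative chaos

We use the following consequence of Kahane's convexity inequality and moment criterion ([16]; Theorems 2.1 and 2.11 of the review cited there).

*Let $G$ be a continuous centered Gaussian field on a square $S$ of side $r$. Suppose that $\mathbb E\,G(y)G(y')\le\beta^2\ln(r/|y-y'|)+C_0$ with $0<\beta<2$. Then*

$$\mathcal M=r^{-2}\int_Se^{G-\mathbb EG^2/2}\quad\text{obeys}\quad\mathbb E\mathcal M^p\le C(\beta,p,C_0)\quad\text{for }0<p<4/\beta^2.\tag{A1}$$

If in addition $\sup\mathbb EG^2=O(\ln r)$, then as $r\to\infty$,

$$\mathbb E|\ln\mathcal M|=O(\sqrt{\ln r}).\tag{A2}$$

Indeed, $\mathbb E\mathcal M=1$ and Eq. (A1) holds for some $p>1$. The Paley–Zygmund and Markov inequalities then give $\mathbb P(c\le\mathcal M\le1/c)\ge c$. The Gaussian Poincaré inequality gives $\mathrm{Var}\ln\mathcal M\le\sup\mathbb EG^2$. These two facts imply Eq. (A2).

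Now let $S$ have side $r$, with $c\le r\le L/2$. Let $\hat X$ be the mean of $X$ over a disc or square of size comparable to $r$, within distance $O(r)$ of $S$. By Eq. (2.3), the covariance of $X-\hat X$ on $S$ is

$$\ln r-\ln_+|y-y'|+O(1).\tag{A3}$$

Put $Z=\int_Se^{\gamma(X-\hat X)}$. All estimates below hold equally with $\gamma\to-\gamma$. In an upper bound, $r^{o(1)}$ stands for $C_\epsilon r^\epsilon$ with arbitrary $\epsilon>0$.

### 2. Moments of $V_u$

We first show that

$$\mathbb EZ^\lambda\le r^{\lambda F+o(1)}.\tag{A4}$$

For $\gamma<2$, the condition $\lambda<4/\gamma^2$ reads $F^2<8(F-1)$. This holds because $2<F<4$, so Eq. (A1) applies.

For $\gamma\ge2$, divide $S$ into $O(r^2)$ cells of side at most one. Then

$$Z^{2/\gamma}\le\sum_{\rm cells}\sup_{\rm cell}e^{2(X-\hat X)}.$$

Each term has mean at most $r^{2+o(1)}$, by Eq. (A3), Hölder's inequality and the Gaussian tails of $\sup_{\rm cell}|\nabla X|$. Since $\lambda=2/(2\gamma-1)<2/\gamma$ and $F=2\gamma$, Jensen's inequality gives Eq. (A4).

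By subdivision, Eq. (A4) extends to $r=O(L)$. Covering $\mathcal A_u$ with $O(1)$ squares gives the required bound on $Z_u^\pm(\mathcal A_u)$.

To bound $\Theta_u$, let $r=e^k$ for integers $k\le u+2$. Let $\mathcal S_r$ be the family of squares of side $r$, with corners in $(r/2)\mathbb Z^2$, that meet $\mathcal A_u$. Two points of $\mathcal A_u$ within distance $r/2$ lie in a common such square. Hence

$$\frac1{|y-y'|}\le C\sum_r\frac1r\sum_{S\in\mathcal S_r}\mathbf 1_S(y)\mathbf 1_S(y').$$

The squares of each size have bounded overlap, so

$$\Theta_u\le C\sum_r\ \max_{S\in\mathcal S_r}\ \frac1r\Big(\int_Se^{\gamma X}\int_Se^{-\gamma X}\Big)^{1/2}.$$

The mean of $X$ over $S$ cancels in the product.

For $r\ge1$, bound the maximum by a sum, and use Cauchy–Schwarz and Eq. (A4). The $\lambda$-th moment of the term with side $r$ is at most

$$C(e^u/r)^2\,r^{\lambda z+o(1)}\le e^{[\lambda z+o(1)]u},$$

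because $\lambda z=Q^2/2\ge2$. There are $u+3$ such terms.

The terms with $r<1$ sum to at most $C\exp(C\sup|\nabla X|)$, where the supremum runs over $O(e^{2u})$ unit cells. Every moment of this quantity is $e^{o(u)}$. This proves the bound on $V_u$.

### 3. Moments of $U_u$

For $\gamma<2$, Eq. (A2) gives $\mathbb E\ln Z=[2+\gamma^2/2+o(1)]\ln r$. The function $\mathbb E\ln Z$ is convex in $\gamma$. Extrapolating chords whose endpoints tend to $2$ gives the lower bound $4+2(\gamma-2)=2\gamma$ for the coefficient when $\gamma\ge2$. Thus, for all $\gamma$,

$$\mathbb E\ln Z\ge[F-o(1)]\ln r.\tag{A5}$$

Fix $n$. Choose $n$ subsquares of $S$ with side $c_nr$ and mutual distances at least $c_nr$. Let $Z_i$ be their contributions to $Z$, and put $H=n^{-1}\sum_i\ln Z_i\le\ln Z$. By Eq. (A5), $\mathbb EH\ge[F-o(1)]\ln r$.

Regard $H$ as a function of the independent standard Gaussians that generate $X$. Its gradient is an average of the gradients of the linear functionals $\gamma n^{-1}\sum_i(X-\hat X)(y_i)$, with $y_i$ in the $i$-th subsquare. By Eq. (A3), its squared Lipschitz constant is therefore at most $\gamma^2n^{-1}\ln r+C_n$. Gaussian concentration gives

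$$\mathbb EZ^{-k}\le\mathbb Ee^{-kH}\le r^{-kF+k^2\gamma^2/2n+o(1)}.$$

Since $n$ is arbitrary, the bound on $U_u$ follows.

### 4. Reweighted ensembles

For $y\in\mathcal A_u$, Eq. (2.3) shows that $\mathbb E[X(y)B_v]$ and $\mathbb E[X_u(0)B_v]$ both equal $(v-u)_++O(1)$. Passing to $\mathbb P_\Xi$ therefore shifts $X-X_u(0)$ on $\mathcal A_u$ by a uniformly bounded function. The integrands and the kernel defining $U_u$ and $V_u$ are positive, so both variables change by bounded factors. This completes the proof of Lemma 1. ∎
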